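\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\title{\textbf{The Bethe--Sommerfeld Problem for Periodic Elliptic Operators with Variable Leading Coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Bethe--Sommerfeld conjecture in the plane for every smooth periodic second order elliptic operator whose geodesic flow has one Diophantine invariant graph. The lower order terms are arbitrary. The admissible leading coefficients form an open set, which contains all constant, layered and separable media, of any contrast. Near these media we also obtain the complete asymptotic expansion of the spectral function. For H\"older coefficients of exponent less than $1/2$, we show that the conjecture fails generically in every dimension $d\ge2$. In particular, there are three-dimensional periodic media of arbitrarily small contrast with infinitely many spectral gaps.
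\end{abstract}

\section{Introduction and main results}

This paper concerns the high energy spectrum of the operators of periodic homogenization. We consider the scalar operator
\[
\cL=\rho^{-1}\big\{-\dv(A\nabla+V)+\overline V\cdot\nabla+c\big\}\qquad\text{in }L^2(\R^d,\rho\,dx),\quad d\ge2 .
\]
For $\rho=1$ and real $V$, this is the scalar symmetric case of the operators for which Q. Xu \cite{Xu} extended the uniform estimates of M. Avellaneda and F. Lin \cite{AL}. The estimates in \cite{Xu} are proved after adding a constant that makes the operator coercive. We ask what happens at the other end of the spectrum: can $\cL-E$ be invertible for arbitrarily large $E$? The Bethe--Sommerfeld conjecture, originally made for $-\Delta+c$ in $\R^3$, predicts that it cannot. Equivalently, the spectrum $\sigma(\cL)$ should have only finitely many gaps (see the survey \cite{Ku}).

The coefficients $\rho,c$ are real, $A=(a_{ij})$ is real and symmetric, and $V$ takes values in $\mathbb C^d$. We always assume that they are bounded and satisfy the first two conditions below. The third is used for smooth coefficients in the plane.
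\begin{itemize}
\item The ellipticity condition: $A\ge\mu_0I$ and $\rho\ge\mu_0$ for some $\mu_0>0$.
\item The periodicity condition: $A,V,c,\rho$ are $\Z^d$-periodic.
\item The invariant torus condition: there are a smooth function $S$ with periodic gradient, a smooth diffeomorphism $F$ with $F(x)-x$ periodic, and a constant vector $\omega\in\R^2$ such that
\begin{equation}\label{torus}
A\nabla S\cdot\nabla S=\rho,\qquad F_*\big(\rho^{-1}A\nabla S\big)=\omega,\qquad
|\omega\cdot n|\ge\gamma|n|^{-s}\quad(n\in\Z^2\setminus\{0\})
\end{equation}
for some $\gamma>0$ and $s\ge1$.
\end{itemize}
The first equation in \eqref{torus} is the cell problem for the eikonal equation. The whole condition says that the geodesic flow of the metric $\rho A^{-1}$ has a KAM torus which is a graph over $\T^2$, with rotation vector $\omega$. It does not involve $V$ or $c$, and it is not a smallness condition.

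Our main idea in the plane is to use the torus twice. It carries an approximate Bloch wave whose energy can be tuned. Together with its time reverse, it also cuts the energy surface into two parts, and in each part the group velocity transversal to $\omega$ has a fixed sign. This sign is all we need to know about the other Bloch waves, however chaotic the geodesic flow may be.

We now state the results.

\begin{thm}[Finitely many gaps]\label{thm:1}
Let $d=2$. Suppose that the coefficients of $\cL$ are smooth and that \eqref{torus} holds. Then there is $E_0$ such that, for every $E\ge E_0$, the interval $[E-E^{-3},E+E^{-3}]$ lies in one spectral band of $\cL$. In particular, $[E_0,\infty)\subset\sigma(\cL)$.
\end{thm}

For $-\Delta+c$ the conjecture was proved for $d=2$ by V. Popov and M. Skriganov and by B. Dahlberg and E. Trubowitz \cite{DT}, for $d=3$ by M. Skriganov \cite{Sk}, and for all $d$ by L. Parnovski \cite{Pa}. L. Parnovski and A. Sobolev \cite{PS} allowed general perturbations of lower order, including magnetic potentials. V. Ivrii \cite{Iv} treated semiclassical perturbations of size $O(h^\varkappa)$, $\varkappa>0$. In all these works the principal symbol is independent of $x$. For a variable principal part, the earlier results known to us rely on exact separation of variables, as in M. Vorobets \cite{Vo}. To our knowledge, Theorem \ref{thm:1} is new even for $-\dv(a\nabla)$ and $-\rho^{-1}\Delta$ with $a$ and $\rho$ close to $1$. These two operators describe the polarizations of a two-dimensional photonic crystal.

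Finding a simple Bloch eigenvalue and moving it across $E$ is the classical strategy of Skriganov and Veliev (see \cite{Pa}). Approximate Bloch waves on KAM tori were studied by J. Asch and A. Knauf \cite{AK}. By themselves, such approximations can only show that gaps are short.

\begin{thm}[Complete spectral asymptotics]\label{thm:2}
Let $d=2$. Suppose that the coefficients of $\cL$ are smooth and that \eqref{torus} holds with three pairwise non-parallel vectors $\omega$. Let $e(E;x,y)$ be the kernel of $\one_{(-\infty,E]}(\cL)$. Then there are smooth periodic functions $e_j$ such that, for every $J$ and uniformly in $x$,
\begin{equation}\label{exp}
e(E;x,x)=\sum_{j=0}^{J}e_j(x)E^{1-j}+O(E^{-J})\qquad\text{as }E\to\infty .
\end{equation}
\end{thm}

Integrating \eqref{exp} over a cell gives the complete expansion of the integrated density of states. For Schr\"odinger operators, such expansions are due to L. Parnovski and R. Shterenberg \cite{PSh1,PSh2}.

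\begin{cor}\label{cor:1}
Let $G_0$ be a smooth, periodic, positive definite $2\times2$ matrix function. Suppose that $G_0$ depends only on $x_1$, or that $G_0=(f_1(x_1)+f_2(x_2))^{-1}I$. Then there are $r\in\mathbb N$ and $\varepsilon_0>0$ such that the conclusions of Theorems \ref{thm:1} and \ref{thm:2} hold for all smooth $A,\rho,V,c$ with $\|\rho^{-1}A-G_0\|_{C^r}<\varepsilon_0$.
\end{cor}

The Lipschitz estimates in \cite{AL,Xu} need only H\"older continuous leading coefficients. In that class the answer to our question is different. Let $\mathcal C^\tau$ be the closure of the smooth periodic functions in $C^{0,\tau}$. Denote by $\mathcal A^\tau$ the positive definite symmetric matrix functions with entries in $\mathcal C^\tau$, and by $\mathcal R^\tau$ the positive functions in $\mathcal C^\tau$.

\begin{thm}[Infinitely many gaps]\label{thm:3}
Let $d\ge2$, $0<\tau<1/2$ and $0<\beta<1/2-\tau$. For every $A$ in a dense $G_\delta$ subset of $\mathcal A^\tau$, the operator $\cL=-\dv(A\nabla)$ satisfies
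\begin{equation}\label{thin}
\big|\sigma(\cL)\cap[E,2E]\big|<\exp(-E^\beta)
\end{equation}
for arbitrarily large $E$. Hence its spectrum has infinitely many gaps. The same holds for $\cL=-\rho^{-1}\Delta$ and every $\rho$ in a dense $G_\delta$ subset of $\mathcal R^\tau$.
\end{thm}

\begin{cor}\label{cor:2}
Let $d\ge2$ and $0<\rho_1<\rho_2$. There is a measurable periodic function $\rho$, taking only the values $\rho_1$ and $\rho_2$, such that $-\rho^{-1}\Delta$ has infinitely many spectral gaps.
\end{cor}

Any finite number of gaps can be produced by high contrast or by degenerating geometry \cite{FK,Po}. In Theorem \ref{thm:3} the contrast may be arbitrarily close to $1$. The closest idea known to us is that of D. Damanik, J. Fillman and A. Gorodetski \cite{DFG}. Building on A. Avila \cite{Av}, they obtained limit-periodic Schr\"odinger operators with thin spectrum by adding one-dimensional operators. Here the period is fixed, and the medium to be approximated is not separable. We seal each cell by thin layers that reflect waves at all angles of incidence. The use of resonant oscillations in H\"older coefficients to trap waves goes back to F. Colombini and S. Spagnolo; see also \cite{CZ}.

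Finally, we point out what is not decided here. We do not treat smooth coefficients for $d\ge3$, where an invariant torus no longer separates the energy surface. Nor do we treat smooth planar media without such a torus, and we do not claim that the exponent $1/2$ is optimal.

\section{Preliminaries}

\begin{remark}\label{rm:floquet}
We use standard Floquet theory \cite{Ku}. The operator $\cL$ is the direct integral of operators $\cL(k)$ with compact resolvent and eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$. The $j$-th band is the range of $\lambda_j$, and $\sigma(\cL)$ is the union of the bands. By the min-max principle, at most $CE^{d/2}$ bands meet $(-\infty,E]$ when $E\ge1$.

For an analytic one-parameter family of closed symmetric forms with fixed domain and compact resolvent, the ordered eigenvalues are continuous and piecewise analytic. Their derivative is the derivative of the form at a suitable unit eigenvector \cite[Chapter VII]{Ka}. We refer to this as the Hellmann--Feynman formula.
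\end{remark}

For $v\in\R^2$ we write $D_v=-iv\cdot\nabla$.

\begin{lemma}\label{lem:normal}
Under the assumptions of Theorem \ref{thm:1}, the change of variables $F$ and multiplication by a smooth function transform $\cL$ unitarily into
\begin{equation}\label{normal}
H=D_\omega^2+D_\nu aD_\nu+bD_\nu+D_\nu b+W\qquad\text{in }L^2(\R^2,dx).
\end{equation}
Here $\nu$ is a constant vector not parallel to $\omega$, the functions $a,b,W$ are real, smooth and periodic, and $a>0$. The operators $H$ and $\cL$ have the same bands.
\end{lemma}

\begin{proof}
Change variables and conjugate by the square root of the density. We obtain a periodic operator, self-adjoint in $L^2(dx)$, with principal symbol $G\xi\cdot\xi$. In the new variables $G\nabla S=\omega$ and $\omega\cdot\nabla S=1$.

Write $S=P\cdot x+\phi$ with $\phi$ periodic. Then $\omega\cdot\nabla\phi$ is a constant with mean zero. Since $\omega$ has irrational slope, $\phi$ is constant. Thus $GP=\omega$ and $P\cdot\omega=1$. The symmetric matrix $G-\omega\otimes\omega$ annihilates $P$, so it equals $a\,\nu\otimes\nu$, where $\nu$ is a unit vector orthogonal to $P$. Ellipticity gives $a>0$.

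The operator now has the form \eqref{normal}, with $D_\omega$ replaced by $D_\omega+b_1$ for some real periodic $b_1$. By the Diophantine condition, $\omega\cdot\nabla\psi=-b_1$ has a smooth solution with periodic gradient. Conjugation by $e^{i\psi}$ removes $b_1$, and only translates the quasimomentum.
\end{proof}

Let $\Lambda=\{(\omega\cdot n,\nu\cdot n):n\in2\pi\Z^2\}$. This is a lattice in $\R^2$, and
\begin{equation}\label{dio}
|m_1|\ge\gamma'|m|^{-s}\qquad\text{for }m\in\Lambda\setminus\{0\},
\end{equation}
with $\gamma'>0$. In the Fourier basis, the fibers of $H$ act on $\ell^2(\Lambda)$ by
\[
H(k)=\xi_1^2+\xi_2a\xi_2+b\xi_2+\xi_2b+W,\qquad k\in\R^2 .
\]
Here $\xi_i$ is multiplication by $k_i+m_i$, and $a,b,W$ act by convolution with their Fourier coefficients.

For a large number $N$ put
\[
R=N^{1/(20s)},\qquad\text{so that }R^2\le N^{1/10}\text{ and }R^{-s}=N^{-1/20}.
\]
Let $H^R$ be obtained by deleting the Fourier coefficients of $a,b,W$ with $|m|>R$. The coefficients change by $O(N^{-\infty})$ in every $C^r$ norm. By the min-max principle, the ordered eigenvalues below $4N^2$ also change by $O(N^{-\infty})$, uniformly in $k$.

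Write $H^R(k)=\mathsf D+T$, where $T$ has zero diagonal and $\mathsf D$ is diagonal with entries
\[
d_m(k)=(k_1+m_1)^2+q(k_2+m_2),\qquad q(t)=\bar at^2+2\bar bt+\bar W .
\]
Here bars denote mean values. We have $T_{mm'}=0$ for $|m-m'|>R$, and for each fixed $n$,
\begin{equation}\label{Tbound}
\big\|\one_{\{|\xi_2|\le nR\}}T\big\|\le C_nR^2\le C_nN^{1/10}.
\end{equation}
By \eqref{dio}, two distinct sites $m,m'$ of the strip $\{|\xi_2|\le nR\}$ satisfy
\begin{equation}\label{sep}
|m_1-m_1'|\ge C_n^{-1}N^{-1/20}.
\end{equation}

\section{Overlap of the bands}

In this section $N$ is large and constants do not depend on $N$. The letters $a,b,W$ denote the truncated coefficients, so $a\ge a_0>0$. We consider quasimomenta with
\begin{equation}\label{box}
|k_1-N|\le N^{-1/2},\qquad 0\le k_2\le1,
\end{equation}
and use the following subsets of $\Lambda$:
\[
\Sigma=\{|m_2|\le100R\},\qquad B=\{|m|\le100R\},\qquad U^\pm=\{\pm m_2\ge R\}.
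\]
By \eqref{sep}, the only site of $\Sigma$ with $|m_1|\le N^{-1/10}$ is $0$. Likewise, at most one site $m^*\in\Sigma$ has $|m_1^*+2N|\le N^{-1/10}$. If there is none, statements about $m^*$ are to be ignored. On $\Sigma$ we have $d_m-N^2=(|\xi_1|-N)(|\xi_1|+N)+O(R^2)$. Therefore
\begin{equation}\label{nonres}
|d_m(k)-N^2|\ge N^{4/5}\qquad\text{for }m\in\Sigma\setminus\{0,m^*\}.
\end{equation}

\begin{lemma}[An approximate Bloch wave]\label{lem:probe}
There is a real analytic function $\mu(k)$ on \eqref{box} such that
\begin{equation}\label{probe}
\operatorname{dist}\big(\mu(k),\sigma(H^R(k))\big)\le N^{-40},\qquad \partial_{k_1}\mu=2N+O(R).
\end{equation}
The set $\{\mu=N^2\}$ is an analytic curve $k(t)=(k_1(t),t)$, $0\le t\le1$, and
\begin{equation}\label{curve}
k_1(t)=N-\frac{q(t)}{2N}+O(N^{-8/5}),\qquad |k_1'(t)|\le\frac CN .
\end{equation}
\end{lemma}

\begin{proof}
We have $m^*\notin B$ and $d_0=N^2+O(N^{1/2})$. By \eqref{Tbound} and \eqref{nonres}, the compression of $H^R(k)$ to $\ell^2(B)$ has exactly one eigenvalue $\mu(k)$ within $CN^{1/10}$ of $d_0$. It is simple, hence analytic.

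Let $\psi$ be a unit eigenvector, extended by zero. The eigenvalue equation at the sites $m\ne0$ gives $\|\psi\|_{\ell^2(m\ne0)}\le CN^{-7/10}$ and
\[
\|\psi\|_{\ell^2(|m|>r+R)}\le CN^{-7/10}\|\psi\|_{\ell^2(|m|>r)}\qquad(r\ge0).
\]
Iterating, we find $\|\psi\|_{\ell^2(|m|>99R)}\le N^{-50}$. Thus $\|(H^R(k)-\mu)\psi\|\le N^{-40}$.

The equation at $m=0$ gives $\mu=k_1^2+q(k_2)+O(N^{-3/5})$. Also $\|\xi_2\psi\|\le C$. Hence
\[
\partial_{k_1}\mu=2\langle\xi_1\psi,\psi\rangle=2N+O(R),\qquad
\partial_{k_2}\mu=2\operatorname{Re}\langle a\xi_2\psi,\psi\rangle+2\langle b\psi,\psi\rangle=O(1).
\]
The implicit function theorem now yields \eqref{curve}.
\end{proof}

Let $H^\pm(t)$ be the operator defined by restricting the form of $H^R(k(t))$ to $\ell^2(U^\pm)$. These operators contain almost all the Bloch waves of energy near $N^2$. They are not small perturbations of diagonal matrices, but their eigenvalues are monotone in $t$.

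\begin{lemma}[Choice of the quasimomentum]\label{lem:choice}
There is $c_0>0$ such that, for every large $N$, some $t\in[0,1]$ satisfies
\begin{equation}\label{good}
\operatorname{dist}\big(N^2,\sigma(H^\pm(t))\big)\ge N^{-3},\qquad |d_{m^*}(k(t))-N^2|\ge c_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be a unit eigenvector of $H^\pm(t)$ with eigenvalue at most $2N^2$. Then $\|\xi_1u\|\le CN$. The $t$-derivative of the form at $u$ is
\begin{equation}\label{HF}
2k_1'(t)\langle\xi_1u,u\rangle+2\langle bu,u\rangle+2\operatorname{Re}\langle a\xi_2u,u\rangle .
\end{equation}
The first two terms are bounded, by \eqref{curve}.

On $U^\pm$ we have $\xi_2=\pm\zeta^2$, where $\zeta_m=|t+m_2|^{1/2}\ge(R-1)^{1/2}$. The matrix $\frac12(a\zeta^2+\zeta^2a)-\zeta a\zeta$ has entries $\frac12\hat a(m-m')(\zeta_m-\zeta_{m'})^2$. Its norm is at most $\frac12\sum_m|m||\hat a(m)|\le C$. Therefore
\[
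\pm\operatorname{Re}\langle a\xi_2u,u\rangle\ge a_0(R-1)-C .
\]
So, for large $N$, every ordered eigenvalue of $H^+(t)$ has derivative at least $1$ while it is below $2N^2$. For $H^-(t)$ the derivative is at most $-1$. Each eigenvalue is thus within $N^{-3}$ of $N^2$ on a set of $t$ of measure at most $2N^{-3}$. Only the first $CN^2$ eigenvalues can lie below $2N^2$. Hence the first condition in \eqref{good} fails on a set of measure $O(N^{-1})$.

Since $N+m_1^*=-N+O(1)$, formula \eqref{curve} gives
\[
d_{m^*}(k(t))=(N+m_1^*)^2+q(t)+q(t+m_2^*)+O(N^{-3/5}).
\]
Apart from the error, this is a quadratic polynomial in $t$ with leading coefficient $2\bar a>0$. So the second condition fails on a set of measure at most $C\sqrt{c_0}$. We choose $c_0$ to make this less than $1/2$.
\end{proof}

\begin{lemma}[Simplicity]\label{lem:simple}
If $t$ satisfies \eqref{good}, then $H^R(k(t))$ has at most one eigenvalue, counted with multiplicity, in $[N^2-N^{-4},N^2+N^{-4}]$.
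\end{lemma}

\begin{proof}
Otherwise, a combination of two eigenvectors gives a unit vector $u$ with $u_0=0$ such that $f=(H^R(k(t))-N^2)u$ has norm at most $N^{-4}$.

On $\Sigma\setminus\{0\}$ put $\Theta=|\mathsf D-N^2|^{1/2}$. Then $\Theta\ge N^{2/5}$ except at $m^*$, where $\Theta\ge\sqrt{c_0}$. Since $T_{m^*m^*}=0$, estimate \eqref{Tbound} gives
\[
\|\Theta^{-1}T\Theta^{-1}\|\le CN^{-3/10}\qquad\text{on }\ell^2(\Sigma\setminus\{0\}).
\]
Let $n(r)=\|\Theta u\|_{\ell^2(|m_2|\le r,\ m\ne0)}$. From $(\mathsf D-N^2)u=f-Tu$ and $u_0=0$ we get $n(100R)\le CN^{1/10}$ and
\[
n(r)\le CN^{-4}+CN^{-3/10}\,n(r+R)\qquad(r\le99R).
\]
By iteration, $\|u\|_{\ell^2(|m_2|\le R)}\le CN^{-4}$.

The matrix $T$ does not connect $U^+$ with $U^-$. So $u^\pm=\one_{U^\pm}u$ satisfies
\[
(H^\pm(t)-N^2)u^\pm=\one_{U^\pm}\big(f-T\one_{\{|m_2|<R\}}u\big).
\]
The right side has norm at most $CN^{-39/10}$, and \eqref{good} gives $\|u^\pm\|\le CN^{-9/10}$. This contradicts $\|u\|=1$.
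\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:1}}]
Put $N=\sqrt E$ and take $k=k(t)$ from Lemma \ref{lem:choice}. By \eqref{probe} and Lemma \ref{lem:simple}, one ordered eigenvalue $\lambda_j(k)$ of $H^R(k)$ is within $N^{-40}$ of $N^2$. All the others are at distance at least $N^{-4}$ from $N^2$.

Set $k^\pm=k\pm(N^{-6},0)$. By the Hellmann--Feynman formula, eigenvalues below $4N^2$ move by at most $CN^{-5}$ between $k$ and $k^\pm$. Thus $\lambda_j(k^\pm)$ is the only eigenvalue within $N^{-4}/2$ of $N^2$. Now \eqref{probe} gives
\[
\lambda_j(k^\pm)=\mu(k^\pm)+O(N^{-40})=N^2\pm(2+o(1))N^{-5}.
\]
Replacing $H^R$ by $H$ changes these numbers by $O(N^{-\infty})$. By continuity, the $j$-th band of $H$ contains $[N^2-N^{-6},N^2+N^{-6}]$. Lemma \ref{lem:normal} completes the proof.
\end{proof}

\section{Propagation estimates \& Spectral asymptotics}

Put $h=1/N$. Fix $\varphi\in C_0^\infty(1/2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ near $1$. The first lemma says that waves do not cross the invariant torus in polynomial time. A related use of non-resonant sites as barriers appears in J. Bourgain \cite{Bo}.

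\begin{lemma}\label{lem:barrier}
Let $H$ be as in \eqref{normal}. For every $L$, uniformly for $|t|\le h^{-L}$,
\[
\big\|\one_{\{\mp D_\nu\ge\sqrt N\}}\,e^{-ithH}\varphi(h^2H)\,\one_{\{\pm D_\nu\ge\sqrt N\}}\big\|=O(h^\infty).
\]
\end{lemma}

\begin{proof}
We work in one fiber, with bounds uniform in $k$. Split $e^{-ith\lambda}\varphi(h^2\lambda)$ smoothly into $O(N^2)$ functions $\Phi(\lambda)$. Each is supported in an interval $[E-1,E+1]$ with $E$ comparable to $N^2$, and satisfies $\int|r\hat\Phi(r)|\,dr\le CN^L$. Fix one of them, and let $\mathsf P$ be the spectral projection of $H(k)$ on that interval.

Fix a large integer $n$. A site of $\{|\xi_2|\le4nR\}$ with $|d_m-E|<N^{4/5}$ has $\big||\xi_1|-\sqrt E\big|\le CN^{-1/5}$. By \eqref{sep} there are at most two such sites. So for some $z\in\{-3nR,0,3nR\}$, the strip $\{|\xi_2-z|\le nR\}$ contains none.

Put $\alpha(r)=\|\one_{\{|\xi_2-z|\le r\}}\mathsf P\|$. Elliptic regularity gives $\|(H-H^R)\mathsf P\|=O(N^{-\infty})$, so
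\[
(\mathsf D-E)\mathsf P=\mathsf P(H-E)\mathsf P-T\mathsf P+O(N^{-\infty}).
\]
It follows that $\alpha(r)\le C_nN^{-7/10}\alpha(r+R)+O(N^{-\infty})$ for $r\le nR$. Hence $\alpha(R)\le C_nN^{-7n/10}$.

Let $\Pi=\one_{\{\xi_2>z\}}$. The commutator $[T,\Pi]$ involves only sites with $|\xi_2-z|\le R$. Thus $\|[H,\Pi]\mathsf P\|\le C_nN^{-n/2}$. Duhamel's formula for $e^{irH}$ and Fourier inversion give
\[
\|[\Pi,\Phi(H)]\mathsf P\|+\|\mathsf P[\Pi,\Phi(H)]\|\le C_nN^{L-n/2}.
\]
Since $(1-\mathsf P)[\Pi,\Phi(H)](1-\mathsf P)=0$, the same bound holds for $[\Pi,\Phi(H)]$. As $|z|<\sqrt N$, the lemma follows by summing over the pieces and taking $n$ large.
\end{proof}

The next proof is a minimal velocity argument in the manner of \cite{HSS}. We use the standard semiclassical calculus \cite{DS,Zw}, and write $p=\rho^{-1}A\xi\cdot\xi$.

\begin{lemma}\label{lem:return}
Under the assumptions of Theorem \ref{thm:2}, let $K(t;x,y)$ be the kernel of $e^{-ith\cL}\varphi(h^2\cL)$. For all $t_0>0$ and $L$, we have $K(t;x,x)=O(h^\infty)$, uniformly in $x$ and in $t_0\le|t|\le h^{-L}$.
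\end{lemma}

\begin{proof}
Let $S_1,S_2,S_3$ correspond to the three tori. In the coordinates of Lemma \ref{lem:normal} for the $i$-th torus, let $y_i$ be the linear function with $\omega\cdot\nabla y_i=0$ and $\nu\cdot\nabla y_i=1$. In these coordinates
\[
v_i:=\partial_\xi p\cdot\nabla y_i=2a\,\nu\cdot\xi .
\]
Thus $v_i(x,\cdot)$ vanishes exactly on the line spanned by $\nabla S_i(x)$. These three lines are distinct at every $x$. Indeed, the integral curves of $\rho^{-1}A\nabla S_i$ are geodesics of $\rho A^{-1}$, and their mean velocities are not parallel. So at each point with $\xi\neq0$, at least two of the $v_i$ are nonzero.

Fix $x_0$ and a small $\eta>0$. Let $Q$ be a semiclassical pseudodifferential operator with kernel supported in $B(x_0,\eta)^2$. Suppose that its microsupport is compact, and that two of the $v_i$ have a strict fixed sign there. After relabelling and changing the signs of the $y_i$, we may assume $v_1,v_2>0$ there. Put
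\[
u(t)=e^{-ith\cL}\varphi(h^2\cL)Qu_0,\qquad\|u_0\|=1 .
\]
Apply Lemma \ref{lem:barrier} in both coordinate systems. The coordinate changes and multipliers have bounded derivatives, so they preserve the calculus. It follows that, for $|t|\le h^{-L}$, $u(t)$ is microlocalized modulo $O(h^\infty)$ in
\[
\Gamma=\{1/2\le p\le2,\ v_1\ge0,\ v_2\ge0\},
\]
uniformly on $\R^2$. By periodicity and compactness, $v_1+v_2\ge3c_1$ on $\Gamma$ for some $c_1>0$.

Let $\theta=y_1+y_2$ and $\mathsf v=ih[\cL,\theta]$. The principal symbol of $\mathsf v$ is $v_1+v_2$. Choose $C_1$ with $|\nabla\theta|\le C_1$. Take a function $f$ with $f'=-g^2$, where $g\in C_0^\infty(\R)$ is real, such that
\[
f=1\ \text{ on }(-\infty,\theta(x_0)-2C_1\eta],\qquad f=0\ \text{ on }[\theta(x_0)-C_1\eta,\infty).
\]
Evaluate $f$ and $g$ at $\theta-c_1t$. Since $\cL$ is a second order differential operator,
\[
\frac d{dt}\langle fu,u\rangle=-\big\langle(\mathsf v-c_1)gu,gu\big\rangle .
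\]
The function $gu$ is also microlocalized in $\Gamma$. By G\aa rding's inequality, the right side is at most $O(h^\infty)$. At $t=0$ we have $\langle fu,u\rangle=O(h^\infty)$, so this remains true for $0\le t\le h^{-L}$. Hence
\[
\|u(t)\|_{L^2(B(x_0,\eta))}=O(h^\infty)\qquad\text{for }3C_1\eta/c_1\le t\le h^{-L}.
\]

Only finitely many functions $\theta$ occur, so we can fix $\eta$ with $3C_1\eta/c_1\le t_0$ for all of them. Sum over a finite microlocal partition of unity. We obtain $\|\chi e^{-ith\cL}\varphi(h^2\cL)\chi\|=O(h^\infty)$ for $\chi\in C_0^\infty(B(x_0,\eta))$. All derivatives of $K$ are polynomially bounded in $1/h$, so interpolation gives the pointwise estimate. Negative times follow by complex conjugation.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:2}}]
Consider the positive measure $dM(\lambda)=\varphi(\lambda)\,d_\lambda e(h^{-2}\lambda;x,x)$. It satisfies $\int e^{-it\lambda/h}dM=K(t;x,x)$. Let $\chi_0\in C_0^\infty(\R)$ have small support and equal $1$ near $0$, and set
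\[
m(\lambda)=\frac1{2\pi h}\int e^{it\lambda/h}\chi_0(t)K(t;x,x)\,dt .
\]
The short time parametrix and stationary phase \cite[Chapter 10]{DS} give an expansion $m\sim\sum_{j\ge0}h^{j-2}m_j(x,\lambda)$ in the Schwartz class in $\lambda$, uniformly in $x$.

Let $\varrho$ be a nonnegative Schwartz function with $\varrho(0)>0$, $\int\varrho=1$ and $\operatorname{supp}\hat\varrho\subset[-1,1]$. Put $\delta=h^{L+1}$ and $\varrho_\delta=\delta^{-1}\varrho(\cdot/\delta)$. By Lemma \ref{lem:return}, the function $\varrho_\delta*(dM-m\,d\lambda)$ and its primitive are $O(h^\infty)$. By positivity, every interval of length $\delta$ has $M$-measure at most $Ch^{-2}\delta$. So convolution with $\varrho_\delta$ changes the distribution functions of $dM$ and of $m\,d\lambda$ by $O(h^{-2}\delta)$. Thus
\[
M\big((-\infty,1]\big)=\int_{-\infty}^1m\,d\lambda+O(h^{L-1}).
\]
The function $(1-\varphi)\one_{(-\infty,1]}$ is smooth, and $\cL$ is bounded below. Its contribution to $e(h^{-2};x,x)$ therefore has a complete expansion by the functional calculus \cite[Chapter 8]{DS}.

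Since $L$ is arbitrary, $e(E;x,x)$ has a complete expansion in the powers $E^{1-j/2}$. The terms with odd $j$ vanish. Otherwise the Laplace transform would produce half-integer powers of $t$ in the small time expansion of the heat kernel on the diagonal, which has only integer powers when $d=2$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:1}}]
Condition \eqref{torus} depends only on $G=\rho^{-1}A$. We first verify it for $G_0$, with infinitely many directions $\omega$.

It suffices to transform $X=G_0\nabla S$ into $f(x)\omega_0$, with $f>0$ and $\omega_0$ Diophantine. Indeed, let $f_*$ be the harmonic mean of $f$, and solve $\omega_0\cdot\nabla\psi=f_*/f-1$. The diffeomorphism $x\mapsto x+\psi(x)\omega_0$ takes $f\omega_0$ to $f_*\omega_0$.

Suppose that $G_0=(g_{ij}(x_1))$. For small $|t|$ define $S$ by
\[
\partial_2S=t,\qquad g_{11}\partial_1S+g_{12}t=X_1:=(g_{11}-t^2\det G_0)^{1/2}.
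\]
Then $G_0\nabla S\cdot\nabla S=1$, and $X_2/X_1=g_{12}/g_{11}+t\det G_0/(g_{11}X_1)$. A periodic shear in $x_2$ replaces this slope by its mean, which is strictly increasing in $t$.

In the separable case we may assume $f_1,f_2>0$. Take $\nabla S=(\sqrt{f_1+t},\sqrt{f_2-t})$. After reparametrizing each coordinate circle, $X$ has the constant slope $\int_0^1(f_1+t)^{-1/2}\big/\int_0^1(f_2-t)^{-1/2}$, which is strictly decreasing in $t$. In both cases infinitely many Diophantine slopes occur.

We now apply the KAM theorem of D. Salamon and E. Zehnder \cite{SZ}, in the following form. Let a smooth Lagrangian on $\T^2\times\R^2$ have positive definite Hessian in the velocity. Suppose that a smooth diffeomorphism of $\T^2$, homotopic to the identity, maps the lines $x+t\omega$ to extremals, with $\omega$ Diophantine. Then for some finite $r$ the same holds, with the same $\omega$, for every smooth Lagrangian that is sufficiently $C^r$-close on a neighborhood of this invariant torus.

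Apply this to $\frac12G^{-1}\dot x\cdot\dot x$ and three of the tori above. Each new torus is a graph over $\T^2$. Its orbits are dense, so it lies in one energy level. The symplectic form restricted to it is exact and invariant under an irrational linear flow, hence zero. So the torus is the graph of a closed $1$-form. Normalizing the energy gives \eqref{torus}, and Theorems \ref{thm:1} and \ref{thm:2} apply.
\end{proof}

\section{H\"older coefficients \& Spectral gaps}

In this section $d\ge2$, $V=0$ and $c=0$. The pair $(A,\rho)$ is equivalent to the metric $g=\rho A^{-1}$ together with the density $\rho\,dx$. Pulling both back by a diffeomorphism of $\T^d$ does not change the spectrum on $\R^d$.

We call a smooth pair \emph{split} if there is $\delta\in(0,1/4)$ with the following property. For each $j$, in the collar $\{|x_j|<\delta\}$, the coefficients $A,\rho$ are independent of $x_j$, and $a_{jl}=0$ for $l\ne j$.

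\begin{lemma}\label{lem:split}
Let $0<\tau<1$. Every smooth pair is a $C^{0,\tau}$ limit of smooth pairs that become split after a smooth change of variables. Every smooth pair $(I,\rho)$ is a limit of split pairs $(I,\rho')$.
\end{lemma}

\begin{proof}
For $J\subset\{1,\dots,d\}$ let $Y_J=\{x\in\T^d:x_j=0\text{ for }j\in J\}$. Write $x=(z,y)$ with $z=(x_j)_{j\in J}$. By downward induction on $|J|\ge1$, we arrange that
\begin{equation}\label{product}
g=dz^2+g'(y),\qquad\rho=\rho(y)\qquad\text{near }Y_J .
\end{equation}
Suppose this holds for all sets with more than $|J|$ elements. Then \eqref{product} already holds near $Z=\bigcup_{J'\supsetneq J}Y_{J'}$.

The $g$-normal space of $Y_J$ at $y$ is a graph $\{(z,T_0(y)z)\}$. Let $G_1(y)$ be the matrix of $g$ on this space, and put $M=G_1^{-1/2}$. Then $z\mapsto(Mz,T_0Mz)$ is an isometry from Euclidean space onto the normal space. Near $Z$ we have $M=I$ and $T_0=0$. Consider the vector field
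\[
\Big((\log M)z,\ \ T_0M\Big(\int_0^1M^r\,dr\Big)^{-1}z\Big),
\]
cut off to a thin neighborhood of $Y_J$. Its time-one map fixes $Y_J$ pointwise, and its differential there sends $(z,0)$ to $(Mz,T_0Mz)$. After pulling back, $g=dz^2+g'(y)$ at the points of $Y_J$.

Let $\chi$ be a cut-off function equal to $1$ near $0$. Replace $g$ and $\rho$ by
\[
g+\chi(z/\eta)\big(dz^2+g'(y)-g\big),\qquad \rho+\chi(z/\eta)\big(\rho(0,y)-\rho\big).
\]
The change is $O(\eta^{1-\tau})$ in $C^{0,\tau}$, and \eqref{product} now holds. Both operations are trivial for $y$ near $Z$. So they do not disturb what was arranged near the other $Y_{J'}$ with $|J'|\ge|J|$. Each diffeomorphism is chosen before the corresponding $\eta$, so the total change in the original variables is as small as we wish.

The cases $|J|=1$ of \eqref{product} show that the resulting pair is split. If $A=I$, we perform only the modifications of $\rho$.
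\end{proof}

\begin{lemma}[A mirror for all angles]\label{lem:mirror}
Let $0<\tau<\alpha<1/2$, $\delta>0$ and $C_1>0$. There is $c_2>0$ such that, for large $N$, there is a real $w\in C_0^\infty(-\delta,\delta)$ with $\|w\|_{C^{0,\tau}}\le CN^{\tau-\alpha}$ and the following property. If $N^2/2\le\lambda\le3N^2$ and $e\le C_1N^2$, then every complex solution of
\begin{equation}\label{ode}
u''+(e+\lambda w)u=0
\end{equation}
satisfies
\begin{equation}\label{flux}
|\operatorname{Im}(\bar uu')|\le\exp(-c_2N^{1-2\alpha})\sup_{(-\delta,\delta)}\big(|u|^2+|u'|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\kappa=N^{-\alpha}$, and let $C_0$ be a large absolute constant. Consider the numbers $\omega_j=(j\kappa/16)^{1/2}$, $j\in\mathbb N$, with $C_0\kappa/2\le\omega_j^2\le C_1+1$. There are $O(1/\kappa)$ of them. Choose intervals $I_j$, and one more interval $I_0$, in $(-\delta,\delta)$, so that their lengths and the spaces between consecutive intervals are comparable to $\kappa$. Set
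\[
w=-4C_0\kappa\ \text{ on }I_0,\qquad w=\kappa\cos(2\omega_jNx)\ \text{ on }I_j,
\]
and cut off smoothly between the intervals. Then $|w|\le C\kappa$ and $|w'|\le C\kappa N$, which gives the H\"older bound.

We claim that the transfer matrix of \eqref{ode} over some subinterval has spectral radius at least $\exp(c_2N\kappa^2)$. If $e\le C_0\kappa N^2$, then $e+\lambda w$ is a constant at most $-C_0\kappa N^2$ on $I_0$, and the claim is clear.

Otherwise choose $j$ with $e/N^2=\omega_j^2+\vartheta\kappa$ and $|\vartheta|\le1/32$. In the variable $r=\omega_jNx$, the equation on $I_j$ is
\[
u_{rr}+\big(1+\eta(\vartheta+\ell\cos2r)\big)u=0,\qquad \eta=\frac\kappa{\omega_j^2}\le\frac2{C_0},\quad \ell=\frac\lambda{N^2}\in[\tfrac12,3].
\]
By variation of constants, its monodromy over the period $\pi$ is
\[
-I-\frac{\pi\eta}2\begin{pmatrix}0&\vartheta-\ell/2\\-\vartheta-\ell/2&0\end{pmatrix}+O(\eta^2).
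\]
The $2\times2$ matrix displayed here has eigenvalues $\pm(\ell^2/4-\vartheta^2)^{1/2}$, of modulus at least $1/5$. For large $C_0$, the monodromy therefore has spectral radius at least $1+\eta/10$. The number of periods in $I_j$ is comparable to $\kappa N\omega_j$, which is large. Since $\eta\kappa N\omega_j=N\kappa^2/\omega_j$ and $\omega_j$ is bounded, the claim follows.

Let $Y(x)$ be the real matrix with columns $(\operatorname{Re}u,\operatorname{Re}u')$ and $(\operatorname{Im}u,\operatorname{Im}u')$. Its determinant is the constant $\operatorname{Im}(\bar uu')$. If this is nonzero, the transfer matrix from $x$ to $x'$ is $Y(x')Y(x)^{-1}$. Its norm is at most $\|Y(x')\|\|Y(x)\|/|\det Y|$. Together with the claim, this gives \eqref{flux}.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $(A,\rho)$ be split, and let $\tau,\beta$ be as in Theorem \ref{thm:3}. There are smooth periodic functions $\rho_N$, converging to $\rho$ in $C^{0,\tau}$, such that $-\rho_N^{-1}\dv(A\nabla)$ satisfies \eqref{thin} with $E=N^2$ for all large $N$.
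\end{lemma}

\begin{proof}
Fix $\alpha\in(\tau,1/2-\beta)$. Take $w$ from Lemma \ref{lem:mirror}, with $C_1$ large depending on $(A,\rho)$. Extend $w$ periodically and put
\[
\rho_N=\rho+\sum_{j=1}^da_{jj}\,w(x_j).
\]
Let $u$ be a Bloch eigenfunction with quasimomentum $k$ and eigenvalue $\lambda\in[N^2/2,3N^2]$. Normalize it by $\int\rho_N|u|^2=1$ on the unit cell. By elliptic regularity, $\|u\|_{H^2}\le CN^2$ there.

The current $\operatorname{Im}(\bar uA\nabla u)$ is periodic and divergence free. So the Hellmann--Feynman formula for the derivative in $k_j$ reads
\begin{equation}\label{current}
\partial_{k_j}\lambda=2\operatorname{Im}\int_{\T^d}\bar u(A\nabla u)_j\,dx=2\operatorname{Im}\int_{\{x_j=0\}}\bar u\,\partial_ju\;a_{jj}\,dx',
\end{equation}
where $x'$ denotes the variables other than $x_j$.

In the collar $\{|x_j|<\delta\}$, divide the eigenvalue equation by $a_{jj}$. It becomes
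\[
-\partial_j^2u-\lambda w(x_j)u+H'u=0,\qquad
H'=a_{jj}^{-1}\Big\{-\dv'(A'\nabla')-\lambda\rho-\lambda\sum_{l\ne j}a_{ll}w(x_l)\Big\},
\]
where $A'=(a_{il})_{i,l\ne j}$. Because the pair is split, $H'$ is independent of $x_j$. With quasiperiodic boundary conditions it is self-adjoint in $L^2(a_{jj}dx')$, has compact resolvent, and satisfies $H'\ge-C_1N^2$.

Expand $u=\sum_nu_n(x_j)\phi_n(x')$ in an orthonormal basis of eigenfunctions of $H'$. Each $u_n$ solves \eqref{ode} with some $e\le C_1N^2$. By \eqref{current}, \eqref{flux} and the one-dimensional Sobolev inequality,
\[
|\partial_{k_j}\lambda|\le2\sum_n|\operatorname{Im}(\bar u_nu_n')|\le Ce^{-c_2N^{1-2\alpha}}\|u\|_{H^2}^2\le CN^4e^{-c_2N^{1-2\alpha}}.
\]
Integrate this bound along coordinate lines in $k$. A band that meets $[N^2,2N^2]$ cannot leave $[N^2/2,3N^2]$, and has length at most $CN^4e^{-c_2N^{1-2\alpha}}$. There are at most $CN^d$ such bands. Since $1-2\alpha>2\beta$, estimate \eqref{thin} follows.
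\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:3}}]
In either space, let $\mathcal O_n$ be the set of coefficients for which \eqref{thin} holds with some $E>n$. By the min-max principle, the band edges depend continuously on the coefficients in the uniform norm, and locally only finitely many bands meet $[E,2E]$. So $\mathcal O_n$ is open. By Baire's theorem, it remains to prove that $\mathcal O_n$ is dense.

For $\mathcal R^\tau$ this follows at once from Lemmas \ref{lem:split} and \ref{lem:thin}.

Now let $A_0\in\mathcal A^\tau$ be smooth. The same lemmas give smooth pairs $(A_1,\rho_1)$, arbitrarily close to $(A_0,1)$ in $C^{0,\tau}$, that satisfy \eqref{thin} with some $E>n$. Dividing both coefficients by the same constant, we may assume $\int_{\T^d}\rho_1=1$.

The map $\psi\mapsto\det(I+\nabla^2\psi)$ sends periodic $C^{2,\tau}$ functions of mean zero to $C^{0,\tau}$ functions of mean one. Its derivative at $0$ is $\Delta$. By the inverse function theorem, $\det(I+\nabla^2\psi)=\rho_1$ has a solution that is small in $C^{2,\tau}$. It is smooth by elliptic regularity. The diffeomorphism $\Psi(x)=x+\nabla\psi(x)$ transforms $(A_1,\rho_1)$ into $(A_2,1)$, where
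\[
A_2=\big(\rho_1^{-1}\,D\Psi\,A_1\,D\Psi^{T}\big)\circ\Psi^{-1}.
\]
Thus $A_2\in\mathcal O_n$. Since $A_0$ is smooth and $\Psi$ is close to the identity in $C^{1,\tau}$, the matrix $A_2$ is as close to $A_0$ in $C^{0,\tau}$ as we wish. This proves density.

Finally, the spectrum is unbounded. If it had only finitely many gaps, it would contain a half-line, contradicting \eqref{thin}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:2}}]
Let $\mathcal X$ be the set of measurable periodic functions with values in $[\rho_1,\rho_2]$, with the weak-$*$ topology. It is compact and metrizable.

The embedding $H^1(\T^d)\subset L^2(\T^d)$ is compact, so the band edges of $-\rho^{-1}\Delta$ are continuous on $\mathcal X$. The sets $\mathcal O_n$, defined as before with $\beta=1/4$, are therefore open in $\mathcal X$. Smooth functions with values in $(\rho_1,\rho_2)$ are dense in $\mathcal X$. By Theorem \ref{thm:3} with $\tau=1/8$, each $\mathcal O_n$ is dense as well.

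The two-valued functions are dense in $\mathcal X$. They form a $G_\delta$ set, being the zero set of the nonnegative upper semicontinuous function $\rho\mapsto\int(\rho-\rho_1)(\rho_2-\rho)$. By Baire's theorem, this set meets $\bigcap_n\mathcal O_n$.
\end{proof}

\end{document}
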